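\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\UU}{\mathbb U}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\fK}{\mathfrak K}
\newcommand{\fm}{\mathfrak m}
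\newcommand{\sT}{\mathsf T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sR}{\mathsf R}
\newcommand{\sE}{\mathsf E}
\newcommand{\sG}{\mathsf G}
\newcommand{\ex}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ReP}{Re}

\begin{document}

\title{Area law at weak coupling for the Georgi--Glashow model\\
and for centre-stabilized Yang--Mills theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove confinement by monopoles in the non-abelian model for which Polyakov
proposed it. Three-dimensional SU($N$) lattice gauge theory with an adjoint
Higgs field obeys an area law at every inverse gauge coupling $\beta$, once the
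Higgs coupling exceeds $\kappa_0(1+\beta)^{199/200}$. This range allows the
mass of the charged vector bosons to tend to zero in lattice units. We also
prove the area law predicted by \"Unsal and Yaffe for four-dimensional SU($N$)
Yang--Mills theory on $\ZZ^3\times\ZZ/n\ZZ$ with a double-trace deformation,
for every $n$ and all sufficiently weak couplings. Both results come from a
rigorous form of an argument of 't~Hooft: in three dimensions, if a pair of
centre monopoles has bounded free energy, then Wilson loops obey an area law.
We prove this criterion by Gaussian domination for the 't~Hooft operators and a
Peierls argument, and we verify it by splitting the charged field into finite
clusters that can be gauge transformed independently.
\end{abstract}

\section{Introduction}\label{sec:1}

\subsection{The models and the main results}

Polyakov \cite{Po77} argued that monopoles confine static quarks in the
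three-dimensional Georgi--Glashow model, in which an adjoint Higgs field breaks
SU(2) to U(1). Rigorous versions of his argument have concerned the U(1) theory
that is left when the charged vector bosons are removed \cite{GM82,To26}. Here
we treat the non-abelian lattice model itself, and its four-dimensional
relative introduced in \cite{UY08}.

\begin{definition}[Gauge--Higgs models and the area law]\label{def:model}
Let $G\subseteq U(d)$ be a closed subgroup, $\pi$ a finite-dimensional
orthogonal representation of $G$, $\Phi$ a compact invariant subset of its
space, and $\nu$ an invariant probability measure on $\Phi$.
\begin{enumerate}
\item A configuration consists of links $U_e\in G$, with $U_{-e}=U_e^{-1}$, and
Higgs variables $\phi_x\in\Phi$. Their a priori laws are Haar measure and $\nu$.
For $\beta>0$ and $\kappa\ge0$ the action is
\begin{equation}\label{eq:H}
H=\frac\beta2\sum_p|U_p-1|^2+\frac\kappa2\sum_{e=(x,y)}|\pi(U_e)\phi_y-\phi_x|^2 .
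\end{equation}
Here $U_p$ is the product of the links around the plaquette $p$, and matrices
carry the Hilbert--Schmidt norm, so the first sum is the Wilson action.
\item A \emph{periodic state} is a Gibbs measure for $H$ on $\ZZ^3$ that is
invariant under a subgroup of translations of finite index. Limit points of the
measures on large tori are examples.
\item For a unitary representation $\varrho$ of $G$ and a rectangle $\gamma$ of
sides $R,T$ in a coordinate plane, put
$W_\gamma:=\tr\varrho(\prod_{e\in\gamma}U_e)$. The model has an \emph{area law
for $\varrho$} if there are $\sigma>0$ and $C<\infty$ such that
\[
|\mu(W_\gamma)|\le\exp\bigl(-\sigma RT+C(R+T)\bigr)
\]
for all rectangles $\gamma$ and all periodic states $\mu$.
\end{enumerate}
\end{definition}

In the \emph{Georgi--Glashow model}, $G$ is connected, $\pi$ is the adjoint
representation, and $\Phi$ consists of regular elements, that is, of elements
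whose stabilizer is a maximal torus. Polyakov's case is $G=SU(2)$; there one may
take for $\Phi$ the unit sphere, or any spherical shell.

\begin{theorem}[Main theorem]\label{thm:GG}
There is $\kappa_0=\kappa_0(G,\Phi)$ such that, for every $\beta>0$ and every
\[
\kappa\ge\kappa_0(1+\beta)^{199/200},
\]
the Georgi--Glashow model has an area law for each irreducible representation
that is nontrivial on the centre of $G$.
\end{theorem}

The classical mass of the charged vector bosons is of order
$(\kappa/\beta)^{1/2}$ in lattice units. The theorem therefore covers every
fixed value of this mass at weak coupling, and also masses tending to zero as a
power of $\beta$. In the latter case the classical monopoles are smooth and
extend over many lattice spacings. We have not optimized the exponent.

The second model has no Higgs field. Fix $N\ge2$, $n\ge1$ and
$a_1,\dots,a_{\lfloor N/2\rfloor}>0$. \emph{Centre-stabilized Yang--Mills
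theory} \cite[(2.2)--(2.5)]{UY08} is the SU($N$) gauge theory on
$\ZZ^3\times\ZZ/n\ZZ$ with action
\begin{equation}\label{eq:dYM}
\frac\beta2\sum_p|U_p-1|^2+h\sum_{x\in\ZZ^3}P(\Omega_x),\qquad
P(\Omega):=\sum_{j=1}^{\lfloor N/2\rfloor}a_j|\tr\Omega^j|^2,
\end{equation}
where $\Omega_x$ is the holonomy around the circle over $x$.

\begin{theorem}[Four dimensions, on a circle]\label{thm:dYM}
There are $\beta_0,h_0<\infty$, depending on $N$, $n$ and the $a_j$, with the
following property. For all $\beta\ge\beta_0$ and $h\ge h_0$, rectangles in the
three infinite directions obey an area law in the model \eqref{eq:dYM}, for each
irreducible representation of SU($N$) that is nontrivial on the centre.
\end{theorem}

As in \cite{UY08}, the strength of the deformation need not grow with $\beta$.
Both theorems follow from a criterion that holds at all couplings.

\begin{definition}[Centre monopoles]\label{def:twist}
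Let $z$ be a central element of $G$, of finite order $N\ge2$, that acts
trivially on $\Phi$. For a finitely supported integer $2$-cochain $k$, let $H^k$
be \eqref{eq:H} with $z^{k_p}U_p$ in place of $U_p$, and let
$D_k:=e^{-(H^k-H)}$, a positive local function. For unit cubes $c,c'$ and a Gibbs
measure $\mu$ put
\[
\Theta_\mu(c,c'):=\mu(D_k),\qquad\text{where }dk=\one_c-\one_{c'} .
\]
\end{definition}

Two choices of $k$ differ by the coboundary of a finitely supported cochain,
which is removed by multiplying links by powers of $z$. So $\Theta_\mu$ is well
defined. It is the two-point function of the 't~Hooft operator, and
$-\log\Theta_\mu$ is the free energy of a monopole pair. Let $Q_r$ be a
horizontal plate of $r\times r\times1$ cubes.

\begin{theorem}['t~Hooft's criterion]\label{thm:crit}
For every model of Definition~\ref{def:model} and every $z$ as above there is
$A_0=A_0(G,N,\beta)<\infty$ with the following property. Suppose that for one
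$m\in(0,1]$ and one integer $r\ge A_0m^{-N}$,
\begin{equation}\label{eq:crit}
\avg_{c,c'\in Q_r}\Theta_\mu(c,c')\ge m^2\qquad\text{for all periodic states }\mu .
\end{equation}
Then the model has an area law for each irreducible $\varrho$ with
$\varrho(z)\ne1$.
\end{theorem}

\begin{corollary}[Pure gauge theory in a slab]\label{cor:slab}
Consider SU($N$) gauge theory with the Wilson action on
$\ZZ^3\times\{0,\dots,n\}$, with the links of the boundary $\ZZ^3\times\{0\}$
restricted to be diagonal. For $\beta\ge\beta_0(N,n)$, fundamental Wilson loops
parallel to the boundary obey an area law.
\end{corollary}

\begin{corollary}[Pure gauge theory in three dimensions]\label{cor:pure}
Pure SU($N$) gauge theory on $\ZZ^3$ has an area law for the fundamental
representation at each $\beta$ at which, for some $\alpha<2/N$ and $C<\infty$,
$-\log\Theta_\mu(c,c')\le\alpha\log(1+|c-c'|)+C$ for all $c,c'$ and all periodic
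states $\mu$.
\end{corollary}

We do not verify the hypothesis of Corollary~\ref{cor:pure} at weak coupling.
We also obtain no explicit value of $\sigma$, no mass gap and no continuum
limit.

\subsection{Background}

\emph{Groups with a continuous centre.} G\"opfert and Mack \cite{GM82} proved
the area law at all couplings for three-dimensional U(1) with the Villain
action. Tomar \cite{To26} extended it to the Wilson action, and by Fr\"ohlich's
inequality \cite{Fr79} to all groups containing the scalar matrices; see
\cite{Ch26} for logarithmic confinement in these groups. The Georgi--Glashow
model appears in \cite{To26} at $\kappa=\infty$, where it coincides with the
U(1) theory. Finite $\kappa$ at weak gauge coupling is left open there (last
remark of Section~9), and that question was the starting point of this paper.

\emph{Groups with a finite centre.} For SU($N$) the area law is known at strong
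coupling \cite{OS78}. Comparison with the centre \cite{MP79,Fr79} leads to a
$\ZZ_N$ gauge theory, which does not confine at weak coupling. The arguments of
\cite{Po77,UY08} are semiclassical. They do not simply reduce to the U(1) case,
because the charged bosons screen every charge that is blind to the centre
\cite{AG98}. We know of no earlier proof of the area law at weak coupling for
either of the two SU($N$) models.

\emph{Criteria for confinement.} Theorem~\ref{thm:crit} makes precise an
argument of 't~Hooft \cite{tH78}: when his disorder operator has long-range
order, a Wilson loop spans a domain wall. See \cite{KK02} for this picture in
the Georgi--Glashow model. The earlier rigorous criteria ask for more. Those of
Mack and Petkova \cite{MP79} and of Tomboulis and Yaffe \cite{TY85,Ka09} give an
area law when the free energy of a vortex is exponentially small in its
cross-section, and that of Chatterjee \cite{Ch21} gives one under exponential
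decay of correlations with arbitrary boundary conditions. Condition
\eqref{eq:crit} involves no decay, and it can be checked by a variational bound.

\emph{Related work.} The proof of the criterion uses Gaussian domination
\cite{FSS76}, chessboard estimates \cite{FILS78}, and Peierls arguments for
block averages \cite{GJS75} and for operators \cite{FL78}. In its verification,
the splitting of a weight into two positive parts follows \cite{ES88}, the use
of two opposite deformations follows \cite{Pf81}, and the idea of adapting a
deformation to subcritical clusters comes from \cite{ISV02}.

\subsection{Strategy}

\emph{(i) Dual spins} (Section~\ref{sec:3}). In a time slice, the 't~Hooft
operators commute and behave as spins $V_c$ with values in the $N$-th roots of
unity. Their space-time weights are complex, and no correlation inequality is
available for them. However, the weights are reflection positive, and they stay
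so after a small ferromagnetic coupling is divided out. This gives Gaussian
domination (Lemma~\ref{lem:GD}).

\emph{(ii) Domain walls} (Section~\ref{sec:4}). By \eqref{eq:crit}, local
averages $M$ of the spins are rarely small. By step~(i) they rarely vary. Since
$D_k>0$, the number $\ReP M^N$ is rarely much below zero, which prevents the
phase of $M$ from drifting between roots of unity. A static charge frustrates
the spins along every circuit around it, so it lies at the end of a long path of
exceptional blocks. Its energy is therefore linear in the distance to the other
charges (Proposition~\ref{prop:peierls}).

\emph{(iii) Monopole free energy} (Section~\ref{sec:5}). We spread the flux of a
monopole pair inside the unbroken torus, as a Coulomb field of finite energy. If
the charged field were kept fixed, the vector potential would cost an energy
proportional to $|c-c'|$. We therefore change variables so that the charged
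field is nearly white noise, and we collect the remaining interaction in
clusters that do not percolate. On each cluster we make the deformation an exact
gauge transformation. Off the clusters the phases of the charged field do not
enter the weight. The cost is then bounded by the Coulomb energy
(Theorem~\ref{thm:mono}).

\emph{How the paper is organized.} Section~\ref{sec:2} states the standard tools.
Sections~\ref{sec:3} and~\ref{sec:4} prove Theorem~\ref{thm:crit}.
Section~\ref{sec:5} is independent of them. Section~\ref{sec:6} proves
Theorems~\ref{thm:GG} and~\ref{thm:dYM}, and Section~\ref{sec:7} the
corollaries.

\subsection{Conventions}

Lattice distances are $\ell^\infty$ distances, and the third direction is called
vertical. We write $\avg$ for a uniform average, $\|\cdot\|$ for the operator
norm, and $\UU$ for the group of $N$-th roots of unity. Expectation on a torus
$\TT$ is $\ex{\cdot}_\TT$, and $F_x$ is the translate of a local function $F$ by
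$x$. Constants $C$ and $c$ may change from line to line; the letter $c$ also
denotes cubes and faces.

\section{From tori to periodic states}\label{sec:2}

Let $\Gamma=D_1\ZZ\times D_2\ZZ\times D_3\ZZ$, let $\TT$ be a torus whose sides
are multiples of the $D_i$, and let $\Gamma_\TT$ be the image of $\Gamma$ in
$\TT$. For a bounded real local function $F$ the limit
\[
\mathfrak p_\Gamma(F):=\lim\frac1{|\Gamma_\TT|}\log\Bigl\langle\exp\sum_{x\in\Gamma_\TT}F_x\Bigr\rangle_\TT
\]
exists as all sides tend to infinity. We use three standard facts. The first two
express that invariant Gibbs measures are the tangents to the pressure
\cite[Chapters~15 and~16]{Ge11}. The third is the chessboard estimate
\cite[Theorem~4.1]{FILS78}; it applies because \eqref{eq:H} is reflection
positive in the lattice planes.
\begin{itemize}
\item[(F1)] $\mu(F)\le\mathfrak p_\Gamma(F)$ for every $\Gamma$-invariant Gibbs
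measure $\mu$.
\item[(F2)] If $F$ is continuous, $\lim_{t\downarrow0}\mathfrak p_\Gamma(tF)/t$
is the maximum of $\mu(F)$ over these $\mu$.
\item[(F3)] Let $f\ge0$ be a bounded function of the variables in
$\prod_i[0,D_i]$, invariant under the reflections of this box in its three
midplanes. If the sides of $\TT$ are even multiples of the $D_i$, then for all
$S\subseteq\Gamma_\TT$
\[
\Bigl\langle\prod_{x\in S}f_x\Bigr\rangle_\TT\le
\Bigl\langle\prod_{x\in\Gamma_\TT}f_x\Bigr\rangle_\TT^{|S|/|\Gamma_\TT|}.
\]
\end{itemize}

\begin{lemma}\label{lem:transfer}
Let $F$ be a bounded real local function and $\eta>0$. Suppose that along some
sequence of tori with all sides tending to infinity,
$\ex{\prod_{x\in S}F_x}_\TT\le e^{o(|\TT|)}\eta^{|S|}$ uniformly in
$S\subseteq\Gamma_\TT$. Then $\mu(F)\le\eta$ for every $\Gamma$-invariant Gibbs
measure $\mu$.
\end{lemma}

\begin{proof}
For small $t>0$, expanding $\prod_x(1+tF_x)$ and using (F1) gives
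$\mu(\log(1+tF))\le\log(1+t\eta)$. Divide by $t$ and let $t\downarrow0$.
\end{proof}

For $f$ as in (F3) on the unit cube, put
$\|f\|_*:=\limsup\ex{\prod_{x\in\TT}f_x}_\TT^{1/|\TT|}$, along the cubic tori of
even side. For a periodic state $\mu$ and a finite set $A\subset\ZZ^3$,
\begin{equation}\label{eq:chess}
\mu\Bigl(\prod_{x\in A}f_x\Bigr)\le\|f\|_*^{|A|}.
\end{equation}
Indeed, apply (F3) and Lemma~\ref{lem:transfer} to $F=\prod_{x\in A}f_x$, with a
period lattice of $\mu$ so sparse that the translates of $A$ are disjoint.
Estimates of this kind appear in \cite{BK06,HP22}.

\section{Dual spins and Gaussian domination}\label{sec:3}

\subsection{The transfer operator}

Fix an even $L$. Let $X=(U,\phi)$ denote a configuration on the planar torus
$(\ZZ/L\ZZ)^2$, and let $\cH$ be the $L^2$ space of the a priori measure. Put
\[
w(U):=e^{-\beta|U-1|^2/2},\qquad w_*:=1/\min\nolimits_Gw .
\]
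Let $B$ be multiplication by $e^{-H(X)}$, with $H$ the action of the planar
torus, and let $K$ have the kernel
\[
K(X,X'):=\mathrm{const}\cdot\prod_ew(U_eU_e'^{-1})\prod_xe^{-\kappa|\phi_x-\phi_x'|^2/2}.
\]
This is a Gaussian kernel on a compact set, so $K$ is positive and of trace
class. We choose the constant so that
\[
\cT:=K^{1/2}BK^{1/2}\qquad\text{and}\qquad\hat\cT:=B^{1/2}KB^{1/2}
\]
have norm $1$. Let $\Pi$ be the projection onto the gauge-invariant functions.
In the temporal gauge, the partition function of the torus
$L\times L\times L_3$ becomes a constant times $\Tr(\Pi\hat\cT^{L_3})$. The
kernel of $\hat\cT$ is strictly positive, so its top eigenfunction is unique and
positive, and hence gauge invariant. Thus
\begin{equation}\label{eq:Z}
1\le\Tr(\Pi\hat\cT^{L_3})\le\Tr\hat\cT .
\end{equation}

For an oriented edge $e$, let $S_e$ act on $\cH$ by the substitution
$U_e\to zU_e$. These unitaries commute with each other, with $K$ and with gauge
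transformations. Their joint eigenvalues are the $\UU$-valued $1$-cochains
$\chi$, and $P_\chi$ denotes the joint spectral projection. The \emph{charge} of
$\chi$ at a vertex $x$ is $\prod_{y\sim x}\chi_{(x,y)}$. It is the eigenvalue of
the gauge transformation by $z$ at $x$.

\subsection{The dual spins}

Orient the faces $c$ of the planar torus anticlockwise. For a $\UU$-valued
function $V$ on the faces put
$(\partial V)_e:=\bar V_{\mathrm{left}(e)}V_{\mathrm{right}(e)}$. This cochain
has no charge, and it determines $V$ up to a constant factor. For $u\in\UU$ let
$w_u(U):=N^{-1}\sum_{k=0}^{N-1}u^kw(z^kU)$. Then
\begin{equation}\label{eq:wu}
\sum_u\bar u^kw_u(U)=w(z^kU),\qquad w_u(zU)=\bar u\,w_u(U),\qquad
\overline{w_u(U)}=w_{\bar u}(U)=w_u(U^{-1}).
\end{equation}
For a $\UU$-valued function $u$ on the faces, let $B_u$ be $B$ with each factor
$w(U_c)$ replaced by $w_{u_c}(U_c)$. By \eqref{eq:wu},
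\begin{equation}\label{eq:Bu}
B=\sum_uB_u,\qquad B_uP_\chi=P_{\chi\partial u}B_u .
\end{equation}
So $B$ and $K$ preserve the \emph{sector}
$\cH_\chi:=\sum_VP_{\chi\partial V}\cH$. We write $\|\cdot\|_\chi$ for the norm
of an operator restricted to it; note that $\|\cT\|_\chi=\|\hat\cT\|_\chi$. On
$\bigoplus_V\cH$ define
\[
(\tilde K_\chi\psi)_V:=KP_{\chi\partial V}\psi_V,\qquad
(\tilde B\psi)_V:=\sum_{V'}B_{V\bar V'}\psi_{V'},\qquad
\tilde\cT_\chi:=\tilde K_\chi^{1/2}\tilde B\tilde K_\chi^{1/2}.
\]
These operators are positive, because the matrix $(w_{v\bar v'}(U))_{v,v'\in\UU}$
has the eigenvalues $w(z^kU)$.

\begin{lemma}\label{lem:lift}
(a) The map $\iota\psi:=N^{-1/2}(P_{\chi\partial V}\psi)_V$ is an isometry on
$\cH_\chi$, and $\tilde\cT_\chi\iota=\iota\cT$.
(b) $\|\tilde\cT_\chi\|\le w_*$.
\end{lemma}

\begin{proof}
(a) Each $\partial V$ arises from $N$ functions $V$, and \eqref{eq:Bu} gives
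$\sum_{V'}P_{\chi\partial V}B_{V\bar V'}P_{\chi\partial V'}=P_{\chi\partial V}B$.

(b) Fix a face $c_0$ and put $\iota_k:=V_{c_0}^k\iota$ for $0\le k<N$. The ranges
of the $\iota_k$ are the eigenspaces of the global rotation of $V$ in
$\bigoplus_VP_{\chi\partial V}\cH$, and this space contains the range of
$\tilde\cT_\chi$. The computation in (a) and the first identity of
\eqref{eq:wu} give $\tilde\cT_\chi\iota_k=\iota_kK^{1/2}B^{(k)}K^{1/2}$, where
$B^{(k)}$ has $w(z^kU_{c_0})$ in place of $w(U_{c_0})$. Finally
$0\le B^{(k)}\le w_*B$.
\end{proof}

\subsection{Gaussian domination}

Define $J>0$ by $e^{2J}=1+1/(Nw_*)$. For a function $g$ of sum zero on a
$2\ell\times2\ell$ square, let $\ex{g,\sG g}$ be the quadratic form of the
inverse Neumann Laplacian of the cube $\{1,\dots,2\ell\}^3$, with $g$ placed on
the bottom layer.

\begin{lemma}[Gaussian domination]\label{lem:GD}
Let $\mathcal B$ be a family of disjoint $2\ell\times2\ell$ squares of faces, and
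let $\chi=1$ on the interior edges of each of them. Let
$g=\sum_{\Delta\in\mathcal B}g_\Delta$, where $g_\Delta$ is a complex function of
sum zero on $\Delta$. Then
\[
\bigl\|\tilde\cT_\chi^{\,\ell}\,e^{\ReP\ex{g,V}}\,\tilde\cT_\chi^{\,\ell}\bigr\|
\le w_*^{2\ell}\exp\Bigl(\frac1{2J}\sum_{\Delta\in\mathcal B}\ex{g_\Delta,\sG g_\Delta}\Bigr).
\]
\end{lemma}

\begin{proof}
\emph{Step 1 (a positive kernel).} For $U\in G$ define a kernel on
$\UU\times\CC$ by
\[
\mathcal K_U\bigl((v,a),(v',a')\bigr):=w_{v\bar v'}(U)\,e^{\frac J2|v-v'|^2}\,
e^{-\frac J2|v+a-v'-a'|^2}.
\]
The product of the first two factors is a Hermitian circulant matrix. Since
$|w_u|\le1$, its eigenvalues are at least $1/w_*-N(e^{2J}-1)=0$. The third factor
is a Gaussian kernel. Hence $\mathcal K_U$ is positive semidefinite.

\emph{Step 2 (reflections).} Consider the torus $L\times L\times2\ell n$ with all
vertical links equal to $1$. Let $d\varpi$ be the a priori measure of the other
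variables, multiplied by the exponential of minus the Higgs part of $H$ and by
the constants of the $2\ell n$ kernels $K$. A \emph{decoration} $\mathfrak d$
assigns an element $(\alpha_{cp},a_{cp})\in\UU\times\CC$ to each cube $c$ and each
face $p$ of $c$. With $c_\pm$ the cubes on the positive and the negative side of
$p$, put
\[
Z(\mathfrak d):=\int d\varpi\sum_V\prod_p
\mathcal K_{U_p}\bigl((\alpha_{c_+p}V_{c_+},a_{c_+p}),(\alpha_{c_-p}V_{c_-},a_{c_-p})\bigr),
\]
where $V$ runs over the $\UU$-valued functions on the cubes. Call $p$
\emph{matched} if its two decorations agree; its factor is then
$w_{V_{c_+}\bar V_{c_-}}(U_p)$. The kernel of $KP_\chi$ is that of $K$ with
$w_{\bar\chi_e}$ in place of $w$. So $Z(\mathfrak d)=\Tr\tilde\cT_1^{\,2\ell n}$
when all plaquettes are matched. We claim that
\begin{equation}\label{eq:dom}
|Z(\mathfrak d)|\le\Tr\tilde\cT_1^{\,2\ell n}\qquad\text{for every }\mathfrak d .
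\end{equation}

A reflection in a pair of opposite lattice planes exchanges two halves of the
torus. Given the links and Higgs variables in the planes, $\varpi$ is a symmetric
product over the halves. By \eqref{eq:wu}, the reflection turns the factor of
each plaquette off the planes into its complex conjugate. The plaquettes in the
planes couple the halves through the kernels of Step~1. The Cauchy--Schwarz
inequality gives $|Z(\mathfrak d)|^2\le Z(\mathfrak d^+)Z(\mathfrak d^-)$, where
$\mathfrak d^\pm$ are the symmetric decorations that agree with $\mathfrak d$ on
one half.

Among the decorations with values in a given finite set, choose a maximizer of
$|Z|$ with the fewest unmatched plaquettes. If it had an unmatched plaquette, we
could reflect in the plane of that plaquette. Both $\mathfrak d^\pm$ would be
maximizers, and one of them would have fewer unmatched plaquettes. This proves
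\eqref{eq:dom}.

\emph{Step 3 (the source).} Let $A$ be the operator in the lemma; it is positive.
In $\Tr A^n$ the source $g$ acts on every $2\ell$-th layer of cubes. Over each
copy of $\Delta\in\mathcal B$ place a cube of side $2\ell$ with that copy as its
bottom layer. These cubes are disjoint. On the dual bonds inside such a cube let
$a:=J^{-1}\nabla\sG g_\Delta$. Then $\ex{g_\Delta,V}=J\ex{a,\nabla V}$, and so
\[
e^{\ReP\ex{g_\Delta,V}}=e^{\ex{g_\Delta,\sG g_\Delta}/2J}\,
e^{\frac J2|\nabla V|^2-\frac J2|\nabla V-a|^2}.
\]
On these bonds $\chi=1$, and elsewhere $\chi$ is a decoration by phases $\alpha$.
Hence $\Tr A^n=Z(\mathfrak d)\exp(\frac n{2J}\sum_\Delta\ex{g_\Delta,\sG g_\Delta})$
for some $\mathfrak d$. Apply \eqref{eq:dom}, take $n$-th roots, let
$n\to\infty$, and use Lemma~\ref{lem:lift}(b).
\end{proof}

\section{The energy of static charges: proof of Theorem~\ref{thm:crit}}\label{sec:4}

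In this section we assume \eqref{eq:crit} and put
$\epsilon:=(m/2)^N/(8N^2)$. The constant $A_0$ is fixed in the proof of
Lemma~\ref{lem:bad}.

\subsection{Tile averages}

Let $L$ be a multiple of $2r$, and divide the faces of the planar torus into
$r\times r$ \emph{tiles} $Q$. To a dual path associate the product of the $S_e$
over the edges it crosses, oriented so that the path crosses from left to right.
For $c,c'\in Q$ let $Y_{cc'}$ be the average of this product over the shortest
dual paths from $c'$ to $c$ in $Q$. Put
\[
F_Q^1:=\avg_{c,c'\in Q}Y_{cc'},\qquad
F_Q^2:=\avg_{c'\in Q}\ReP\bigl(\avg_{c\in Q}Y_{cc'}\bigr)^N .
\]
On a joint eigenspace whose eigenvalue is $\partial V$ on the interior edges of
$Q$, we have $Y_{cc'}=V_c\bar V_{c'}$. There
\begin{equation}\label{eq:FM}
F_Q^1=|M_Q|^2,\qquad F_Q^2=\ReP M_Q^N,\qquad M_Q:=\avg_{c\in Q}V_c .
\end{equation}

\begin{lemma}\label{lem:tiles}
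Let $b_1:=3m^2/4$ and $b_2:=-\epsilon/2$. There is $t>0$ such that for all large
$L$, for $i=1,2$ and for every set $\mathcal S$ of tiles,
\[
\Bigl\|\cT^{1/2}\exp\Bigl(-t\sum_{Q\in\mathcal S}(F_Q^i-b_i)\Bigr)\cT^{1/2}\Bigr\|\le1 .
\]
\end{lemma}

\begin{proof}
Each $F_Q^i$ is a convex combination of products $\prod_eS_e^{k_e}$ over the
interior edges of $Q$. The combination is invariant under $k\to-k$ and under the
reflections of $Q$. Multiplying $K$ by such a product multiplies its kernel by
$D_k$, with $k$ placed on the vertical plaquettes over these edges. Let $D_Q^i$
be the corresponding combination of the $D_k$. It is a continuous, positive,
gauge-invariant function on a box $r\times r\times1$, with the symmetry required
in (F3). In every periodic state, $\mu(D_Q^1)\ge m^2$ by \eqref{eq:crit}, and
$\mu(D_Q^2)\ge0$.

Put $b':=b_i+\epsilon/4$ and $f:=1-t(D_Q^i-b')$. For small $t$ we have $f>0$, and
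(F2) with $\Gamma=r\ZZ\times r\ZZ\times\ZZ$ gives
\[
\mathfrak p_\Gamma(\log f)\le\mathfrak p_\Gamma\bigl(-t(D_Q^i-b')\bigr)<0 .
\]
By (F3), every product of distinct $\Gamma$-translates of $f$ then has
expectation at most $1$ on the torus $L\times L\times L_3$, provided that $L$ and
the even number $L_3$ are large.

Since $\|F_Q^i\|\le1$, for small $t$ the exponential in the lemma is at most
$A:=\prod_{Q\in\mathcal S}(1-t(F_Q^i-b'))$. Moreover
$\|\cT^{1/2}A\cT^{1/2}\|=\|B^{1/2}KAB^{1/2}\|$. The last operator has a strictly
positive kernel and commutes with gauge transformations, so its top eigenfunction
is gauge invariant. By \eqref{eq:Z}, its norm is the limit of the $L_3$-th root
of $\ex{\prod f}_\TT$, the product running over the tiles of $\mathcal S$ in all
layers. This limit is at most $1$.
\end{proof}

\subsection{Good and bad blocks}

Let $\ell$ be a multiple of $r$, and $L$ a large multiple of $2\ell$. For
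$v\in\ell\ZZ^2$ the \emph{block} $\Delta_v$ is the set of faces in
$v+[-\ell,\ell]^2$. It consists of four \emph{quarters} of side $\ell$. Fix a
sector $\cH_\chi$, and call a block \emph{neutral} if $\chi$ has no charge in its
interior. In a neutral block $\Delta$, each joint eigenvalue of the sector equals
$\partial V$ on the interior edges, for a function $V$ on $\Delta$ that is unique
up to a factor in $\UU$. With averages over the tiles of $\Delta$, put
$M_\Delta:=\avg M_Q$ and $\Var_\Delta:=\avg|M_Q-M_\Delta|^2$. A neutral block is
\emph{good} for this eigenvalue if
\[
\text{(G1)}\ \ \avg F_Q^1\ge m^2/2,\qquad
\text{(G2)}\ \ \avg F_Q^2\ge-\epsilon,\qquad
\text{(G3)}\ \ \Var_\Delta\le\epsilon,
\]
and \emph{bad} otherwise.

\begin{lemma}\label{lem:good}
In a good block, $V$ can be chosen so that its average over each quarter is
nonzero and has argument in $(-\pi/N,\pi/N)$.
\end{lemma}

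\begin{proof}
By \eqref{eq:FM}, (G1) and (G3), $|M_\Delta|^2\ge m^2/2-\epsilon\ge m^2/4$.
Taylor's formula in the unit disc gives
$|\avg M_Q^N-M_\Delta^N|\le\binom N2\epsilon$. With (G2) we get
$\ReP M_\Delta^N\ge-N^2\epsilon\ge-\frac12|M_\Delta|^N$. So we can choose $V$ with
$|\arg M_\Delta|\le2\pi/(3N)$. The average over a quarter differs from $M_\Delta$
by at most $2\sqrt\epsilon<|M_\Delta|/N\le|M_\Delta|\sin(\pi/(3N))$.
\end{proof}

For a family $\mathcal B$ of neutral blocks, let $I_i(\mathcal B)$ be the
projection in $\cH_\chi$ onto the eigenvalues for which every block of
$\mathcal B$ violates (G$i$).

\begin{lemma}\label{lem:bad}
For every $\eta>0$ there is $\ell$ such that, for all large $L$, all $\chi$, all
families $\mathcal B$ of disjoint neutral blocks and $i=1,2,3$,
\[
\|\cT^\ell I_i(\mathcal B)\cT^\ell\|_\chi\le w_*^{2\ell}\eta^{|\mathcal B|}.
\]
\end{lemma}

\begin{proof}
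Let $i\in\{1,2\}$. A block that violates (G$i$) has
$\sum_Q(F_Q^i-b_i)\le-2\epsilon\ell^2/r^2$. Lemma~\ref{lem:tiles} therefore gives
the bound $\exp(-2t\epsilon\ell^2|\mathcal B|/r^2)$, in which $t$ does not depend
on $\ell$.

Let $i=3$. Replacing $\chi$ by a suitable $\chi\partial V$, we may assume that
$\chi=1$ inside each block of $\mathcal B$. The map $\iota$ then turns
$\Var_\Delta$ into multiplication by a quadratic form $\ex{V,\Sigma V}$ in the
spins of $\Delta$. Here $(2\ell)^2\Sigma$ is a real orthogonal projection of rank
less than $(2\ell/r)^2$, whose range consists of functions of sum zero.

On such functions $\sG$ is diagonal in the cosine basis of the square. At the
frequency $q\in\frac\pi{2\ell}\{0,\dots,2\ell-1\}^2\setminus\{0\}$ its eigenvalue
is at most $C\ell^{-1}\sum_{q_3}(|q|^2+q_3^2)^{-1}\le C/|q|$. So its $j$-th
largest eigenvalue is at most $C\ell j^{-1/2}$. It follows that
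$\Sigma':=\Sigma^{1/2}\sG\Sigma^{1/2}$ satisfies
\[
\|\Sigma'\|\le C_1/\ell,\qquad\tr\Sigma'\le C_1/r,
\]
with an absolute constant $C_1$. We set $A_0:=2^{N+6}N^2C_1/J$, so that
$4C_1/(Jr)\le\epsilon/2$.

Put $\tau:=J\ell/(4C_1)$. Let the real and imaginary parts of the $g_\Delta$ be
independent centred Gaussian vectors of covariance $2\tau\Sigma$. Then
$\exp(\tau\sum_\Delta\Var_\Delta)=\mathbb E\,e^{\ReP\ex{g,V}}$. By
Lemmas~\ref{lem:lift}(a) and~\ref{lem:GD},
\[
\|\cT^\ell I_3(\mathcal B)\cT^\ell\|_\chi
\le w_*^{2\ell}\Bigl(e^{-\tau\epsilon}\,\mathbb E\,e^{\ex{g_\Delta,\sG g_\Delta}/2J}\Bigr)^{|\mathcal B|}
=w_*^{2\ell}\Bigl(\frac{e^{-\tau\epsilon}}{\det(1-2\tau\Sigma'/J)}\Bigr)^{|\mathcal B|}.
\]
As $\|2\tau\Sigma'/J\|\le\frac12$, the last fraction is at most
$\exp(-\tau\epsilon+4\tau C_1/(Jr))\le e^{-\tau\epsilon/2}$. This tends to $0$ as
$\ell\to\infty$.
\end{proof}

\subsection{The Peierls estimate}

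We fix $\ell$ by Lemma~\ref{lem:bad} with $\eta=(32e)^{-12}$.

\begin{proposition}\label{prop:peierls}
Let $L\ge R$ be large. Suppose that $\chi$ has a nontrivial charge at exactly $k$
vertices, at mutual distances at least $R$. Then
\[
\|\cT\|_\chi\le3w_*\exp\Bigl(-\frac k{2\ell}\Bigl(\frac R{2\ell}-4\Bigr)\Bigr).
\]
\end{proposition}

\begin{proof}
Put $n:=\lfloor R/2\ell\rfloor-2$. If $n<2$ the bound follows from $\|\cT\|=1$,
so let $n\ge2$. For a charged vertex $x$ take a nearest point $v_0\in\ell\ZZ^2$,
and consider the blocks $\Delta_v$ with $2\ell\le|v-v_0|\le n\ell$. They avoid
$x$ and lie at distance less than $R/2$ from it. So they are neutral, and blocks
belonging to different charges are disjoint.

Fix a joint eigenvalue in the sector, and choose $V$ in each good block by
Lemma~\ref{lem:good}. Two good blocks that share a quarter carry the same $V$ on
it, since the condition on the argument fixes the free factor. Suppose that the
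centres of good blocks contained a nearest-neighbour circuit of the annulus around
$v_0$. Shift it by $(\frac12,\frac12)$ to get a closed dual path. Each step of the
circuit gives a segment inside one good block, so the product of the eigenvalues
along the path telescopes to $1$. But this product is the charge at $x$ or its
inverse, a contradiction.

By planar duality, a $*$-connected path of centres of bad blocks crosses each of
the $k$ annuli. Keep the first $n-1$ distinct vertices of each path; there are at
most $16^{k(n-1)}$ possible outcomes. Blocks whose centres agree modulo $2\ell$
are disjoint. Hence at least one twelfth of the $k(n-1)$ blocks are disjoint and
violate the same condition. So the identity of $\cH_\chi$ is at most a sum of at
most $3\cdot32^{k(n-1)}$ commuting projections $I_i(\mathcal B)$, each with
$|\mathcal B|\ge k(n-1)/12$. Multiplying by $\cT^\ell$ on both sides and using
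Lemma~\ref{lem:bad}, we obtain
$\|\cT\|_\chi^{2\ell}\le3w_*^{2\ell}e^{-k(n-1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
The set of periodic states is invariant under the lattice symmetries, so we may
take $\gamma=\partial([0,R]\times\{0\}\times[0,T])$. Let $\mu$ be invariant under
$\Gamma=D\ZZ^3$, with $D>2(R+T)$. Consider a torus $L\times L\times L_3$ with $L$
a large multiple of $2\ell D$ and $L_3$ a multiple of $D$. Let
$S\subseteq\Gamma_\TT$, and for each $x\in S$ choose either $W_{\gamma+x}$ or its
complex conjugate. In the temporal gauge, the expectation of the product is
\[
\Tr\Bigl(\Pi\prod_jA_j\hat\cT^{D-T}\Bigr)\Big/\Tr(\Pi\hat\cT^{L_3}),\qquad
A_j=\sum_\Upsilon\bar\Upsilon\,\hat\cT^{\,T}\,\Upsilon .
\]
Here $j$ labels the layers of $\Gamma_\TT$. If $S$ has $s_j$ points in layer $j$,
then $\Upsilon$ runs over $(\dim\varrho)^{2s_j}$ products of matrix entries of
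$s_j$ horizontal Wilson lines of length $R$, and $|\Upsilon|\le1$.

By Schur's lemma $\varrho(z)$ is a scalar, and it differs from $1$. So $\Upsilon$
maps the space of functions without charge into sectors with $2s_j$ charges at
mutual distances at least $R$, and $\bar\Upsilon$ maps these back. On the space
without charge, which contains the range of $\Pi$,
Proposition~\ref{prop:peierls} gives $\|A_j\|\le\eta_\gamma^{s_j}$, where
\[
\eta_\gamma:=(\dim\varrho)^2\,(3e^4w_*)^T\,e^{-RT/(2\ell^2)} .
\]
By \eqref{eq:Z} the expectation has modulus at most
$\eta_\gamma^{|S|}\Tr\hat\cT$. The last factor does not depend on $L_3$, so it is
$e^{o(|\TT|)}$ if $L_3$ grows fast enough with $L$. Lemma~\ref{lem:transfer},
applied to $F=\ReP(e^{i\alpha}W_\gamma)$ for each real $\alpha$, gives
$|\mu(W_\gamma)|\le\eta_\gamma$.
\end{proof}

\section{The free energy of a monopole pair}\label{sec:5}

\subsection{Statement}

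In this section $G$ is connected. We are given a torus $\sT\subseteq G$ that
contains $z$, a compact set $\hat\Phi\subseteq\Phi$, and an invariant Lipschitz
function $\cV\ge0$ on $\Phi$. We assume the following.
\begin{itemize}
\item[(A1)] The centralizer of $\sT$ is a maximal torus $\sA$ of $G$.
\item[(A2)] $\hat\Phi$ meets each orbit exactly once, and $\sT$ fixes each of
its points.
\item[(A3)] If $\phi\in\hat\Phi$ and $\cV(\phi)\le2$, the stabilizer of $\phi$ is
$\sT$.
\end{itemize}
A site $x$ is \emph{regular} if $\cV(\phi_x)\le2$. Let $f_{\rm deg}$ be the
indicator that $\cV>1$ at all corners of the unit cube.

\begin{theorem}[Bounded monopole free energy]\label{thm:mono}
There is $\lambda_0$, independent of $\nu$, with the following property. If
\[
\lambda:=\beta+\kappa\ge\lambda_0,\qquad\kappa\ge\lambda^{199/200},\qquad
\|f_{\rm deg}\|_*\le\tfrac12,
\]
then there is $m>0$ such that $\Theta_\mu(c,c')+\Theta_\mu(c',c)\ge2m^2$ for all
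cubes $c,c'$ and all periodic states $\mu$.
\end{theorem}

Below, $\lambda$ is large. Constants $C,c$ depend only on the data in (A1) to
(A3). Constants $C'$ may also depend on $\beta$, $\kappa$ and $z$, but never on
$\mu$, on the cubes $c,c'$ or on the volume. We use the scales
\[
s:=\lceil\lambda^{1/100}\rceil,\qquad b:=2s^3,\qquad\delta:=\lambda^{-1/2}s^{19},
\]
and note that $\lambda/\kappa\le s^{1/2}$.

\subsection{Abelian coordinates}

Fix a periodic state $\mu$. At each site apply a gauge transformation, depending
measurably on $\phi_x$, that takes $\phi_x$ into $\hat\Phi$. This does not change
gauge-invariant functions such as $D_k$. Given the Higgs field and the links
outside a finite set, the new links still have density proportional to $e^{-H}$.
From now on $\phi_x\in\hat\Phi$ for all $x$.

Let $\fm$ be the orthogonal complement of the Lie algebra of $\sA$. By (A1), no
nonzero vector of $\fm$ is fixed by $\Ad\sT$. Normal coordinates on $G/\sA$ write
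almost every $U\in G$ uniquely as
\[
U=e^\xi\theta,\qquad\theta\in\sA,\quad\xi\in\fm\text{ inside the tangent cut locus}.
\]
Then $|\xi|$ is the distance from $U\sA$ to $\sA$. Haar measure is a constant times
$j(\xi)\,d\xi\,d\theta$. The function $j$ is $\Ad\sA$-invariant, has bounded
support and is smooth near $0$, with $j(0)=1$. We use these coordinates on the
positively oriented edges. The symbols $\xi_x,\theta_x$ stand for the triples on
the edges that start at $x$, and $j(\xi_x)$ for the product of the three factors.

\begin{lemma}\label{lem:mass}
Let $\phi,\phi'\in\hat\Phi$ with $\cV(\phi)\le2$, and let $U=e^\xi\theta$.
(a) $|d\pi(\xi')\pi(\theta)\phi|\ge c|\xi'|$ for all $\xi'\in\fm$.
(b) $|\pi(U)\phi-\phi'|\ge c|\xi|$.
\end{lemma}

\begin{proof}
The stabilizer of $\pi(\theta)\phi$ is $\sT$, so (a) follows by compactness. By
(A2) and (A3), the left side of (b) vanishes only if $U\in\sT$. It is therefore
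bounded below when $|\xi|$ is. For small $\xi$, note that $\pi(\theta)\phi-\phi'$
is fixed by $\sT$, while $d\pi(\xi)\pi(\theta)\phi$ is orthogonal to all vectors
fixed by $\sT$. So the left side is at least $c|\xi|-C|\xi|^2$.
\end{proof}

Let $\alpha$ run over the three plaquettes and the three edges based at a site
$x$. For a twist $k$ put $\cF_p:=\sqrt\beta\,(z^{k_p}U_p-1)$ and
$\cF_e:=\sqrt\kappa\,(\pi(U_e)\phi_y-\phi_x)$, regarded as functions of $\xi$. Let
$\cL_\alpha$ be the derivative of $\cF_\alpha$ at $\xi=0$. Define
\begin{gather*}
h_x:=\tfrac12\sum_\alpha|\cF_\alpha(\xi)|^2,\qquad
h_x^0:=\tfrac12\sum_\alpha|\cF_\alpha(0)|^2,\\
q_x:=\sum_\alpha|\cL_\alpha\xi|^2+\kappa\sum_{e=(x,y),\ y\text{ not regular}}|\xi_e|^2,
\qquad\mathcal R_x:=h_x-h_x^0-\tfrac12q_x ,
\end{gather*}
where $e$ runs over the edges based at $x$. Then $H^k=\sum_xh_x$, and $q_x$ does
not depend on $k$. All four functions are invariant under
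\begin{equation}\label{eq:sym}
k\to k-d\mathsf n,\qquad\theta_{(x,y)}\to z^{\mathsf n_{(x,y)}}g_x\theta_{(x,y)}g_y^{-1},
\qquad\xi_x\to\Ad(g_x)\xi_x,
\end{equation}
for integer $1$-cochains $\mathsf n$ and $\sT$-valued functions $g$. Taking
$\mathsf n=0$ and $g$ constant, we see that the linear form
$\ex{\cF_\alpha(0),\cL_\alpha\xi}$ is $\Ad\sT$-invariant. Hence it vanishes. If all
sites within distance $1$ of $x$ are regular and have $|\xi_y|\le\varepsilon\le1$,
Taylor's formula then gives
\begin{equation}\label{eq:rem}
|\mathcal R_x|\le C\bigl((\lambda h_x^0)^{1/2}\varepsilon^2+\lambda\varepsilon^3\bigr).
\end{equation}

\subsection{Decoupling the charged field}

Divide $\ZZ^3$ into \emph{cells} $\square$, cubes of $b^3$ sites, and let
$\square^+$ be the union of $\square$ and its $26$ neighbours. Let $\Lambda$ be a
box made of cells. A cell is \emph{inner} if $\square^+\subseteq\Lambda$. We
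condition on the Higgs field and on $(\xi_x,\theta_x)$ for $x\notin\Lambda$.

Let $\cM=\cM(\theta)$ be the matrix of the form $\sum_xq_x$ on fields $\xi$
supported in $\Lambda$. It has range $1$, and its row $x$ depends on $\theta$
only within distance $1$ of $x$. By Lemma~\ref{lem:mass}(a),
$c\kappa\le\cM\le C_0\lambda$ for all $\theta$. Put $\sQ:=1-\cM/(C_0\lambda)$, and
truncate the binomial series of $\cM^{-1/2}$:
\[
\sP:=(C_0\lambda)^{-1/2}\sum_{i=0}^s\binom{2i}i4^{-i}\sQ^i
=:(C_0\lambda)^{-1/2}(s+1)(1-\sR),\qquad\sE:=\sP\cM\sP-1 .
\]
The matrices $\sP$ and $\sR$ have range $s$, and $\sE$ has range $2s+1$. The
coefficients of the series decrease from $1$, so
$1-\sQ^{s+1}\le\cM^{1/2}\sP\le1$. Consequently
\begin{equation}\label{eq:P}
0<\sP\le C\kappa^{-1/2},\qquad\|\sE\|\le2e^{-c\sqrt s},\qquad
0\le\sR\le\vartheta:=\frac s{s+1}.
\end{equation}

At fixed $\theta$ we substitute $\xi=\sP\eta$ in $\Lambda$. Under \eqref{eq:sym},
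$\eta$ transforms as $\xi$ does. In the variables $(\theta,\eta)$, the conditional
weight with twist $k$ is
\begin{equation}\label{eq:weight}
\det\sP\cdot e^{-\sum_xh_x^0-|\eta|^2/2}\cdot u_\partial\prod_{\square\text{ inner}}u_\square,
\qquad
u_\square:=\prod_{x\in\square}j(\xi_x)\,e^{-\mathcal R_x-\frac12\ex{\eta_x,(\sE\eta)_x}} .
\end{equation}
The sum is over the sites within distance $1$ of $\Lambda$. The factor
$u_\partial\ge0$ collects the remaining terms, and it involves only variables
within distance $2b$ of the complement of $\Lambda$.

Call an inner cell \emph{small} if every site $y$ within distance $3s$ of it is
regular and has $|\eta_y|\le s^4$. This is not a condition on $\theta$. Put
\[
v_\square:=\one[\square\text{ is small}]\,\exp\Bigl(-\delta\sum_{x\in\square}(1+h_x^0)\Bigr).
\]
Both $u_\square$ and $v_\square$ are invariant under \eqref{eq:sym} and depend
only on the variables in $\square^+$. In addition, $v_\square$ depends on $\eta$
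only through the norms $|\eta_y|$.

\begin{lemma}\label{lem:minor}
If $\square$ is small, then $|\log u_\square|\le\delta\sum_{x\in\square}(1+h_x^0)$.
In particular $0\le v_\square\le u_\square$ for all $k$, $\theta$ and $\eta$.
\end{lemma}

\begin{proof}
For $y$ within distance $1$ of $\square$, \eqref{eq:P} gives
$|\xi_y|\le C\kappa^{-1/2}s^{3/2}s^4\le\lambda^{-1/2}s^6$. So \eqref{eq:rem} gives
$|\mathcal R_x|\le C\lambda^{-1/2}s^{18}(1+h_x^0)$ for $x\in\square$. Moreover
$|\log j(\xi_x)|\le C\lambda^{-1/2}s^6$ and
$|\ex{\eta_x,(\sE\eta)_x}|\le Cs^{10}e^{-c\sqrt s}$.
\end{proof}

Write $u_\square=v_\square+(u_\square-v_\square)$ in \eqref{eq:weight} and expand.
The weight becomes $\sum_\cO\cW^k_\cO(\theta,\eta)$, where $\cO$ is the set of
\emph{open} cells, those carrying $u_\square-v_\square$. All terms are
nonnegative. For $k=0$ they define an extension $\PP$ of $\mu$, under which, given
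the configuration, the inner cells are open independently with probabilities
$1-v_\square/u_\square$.

\begin{lemma}[Open cells are rare]\label{lem:open}
For every $p>0$ there is $\lambda_0$ such that, under the hypotheses of
Theorem~\ref{thm:mono}, $\PP(\mathcal A\subseteq\cO)\le p^{|\mathcal A|}$ for all
sets $\mathcal A$ of inner cells.
\end{lemma}

\begin{proof}
For a unit cube $c$ let $H_c$ be the part of $H$ on its faces and edges. Consider
the unit cubes with lowest corner in $\square^+$. Call $\square$ \emph{hot} if one
of them has $H_c>s$, and \emph{degenerate} if $\cV>1$ at all their corners.

\emph{Step 1 (hot and degenerate cells).} Some ball of radius $\lambda^{-1/2}$ has
$\nu$-measure at least $\lambda^{-C}$. On a torus, restrict the Higgs variables to
this ball and the links to the ball of the same radius about $1$. This shows that
the partition function is at least $\lambda^{-C|\TT|}$. Since $\sum_cH_c\le4H$, we
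get $\|e^{H_c/4}\|_*\le\lambda^C$. Among any $i$ cells, at least $i/27$ have
disjoint sets $\square^+$. By \eqref{eq:chess}, $i$ given cells are therefore all
hot with probability at most $(27b^3\lambda^Ce^{-s/4})^{i/27}$. By the same
estimate they are all degenerate with probability at most $2^{-b^3i}$.

\emph{Step 2 (the other cells).} Let $\square$ be neither hot nor degenerate.
Along each edge of the cubes considered, $\cV$ changes by at most
$C(s/\kappa)^{1/2}$, and $Cb(s/\kappa)^{1/2}\le1$. So all their corners are
regular. By Lemma~\ref{lem:mass}(b), $|\xi_y|\le C(s/\kappa)^{1/2}$ on
$\square^+$, and $|\xi_y|\le C$ everywhere. Now
\[
\eta=\frac{(C_0\lambda)^{1/2}}{s+1}\sum_{i\ge0}\sR^i\xi,\qquad
|(\sR^i\xi)_y|\le\vartheta^i(2is+1)^{3/2}\max_{|y'-y|\le is}|\xi_{y'}| .
\]
For $y$ within distance $3s$ of $\square$, we split the sum at $i=s^2$ and find
\[
|\eta_y|\le C\lambda^{1/2}s^3\bigl((s/\kappa)^{1/2}+e^{-s/4}\bigr)\le s^4 .
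\]
Thus $\square$ is small. For $x\in\square$ we also have
$h_x^0\le2h_x+C\lambda s/\kappa\le s^2$. Lemma~\ref{lem:minor} gives
$1-v_\square/u_\square\le2\delta b^3(1+s^2)\le32\lambda^{-1/2}s^{30}=:p_1$, and
$p_1\to0$ as $\lambda\to\infty$.

\emph{Step 3.} We have
$\PP(\mathcal A\subseteq\cO)\le\mu\bigl(\prod_{\square\in\mathcal A}
(p_1+\one_{\square\text{ hot}}+\one_{\square\text{ degenerate}})\bigr)$. Each of
the $3^{|\mathcal A|}$ terms of the expansion has at least $|\mathcal A|/3$
factors of one kind. The lemma follows from Steps 1 and~2.
\end{proof}

\subsection{Spreading the flux}

Fix cubes $c\ne c'$ and a twist $k$ with $dk=\one_c-\one_{c'}$. Put
$\rho(x):=1+\dist(x,c\cup c')$. For a plaquette, $\rho$ is evaluated at its base
point, and for a set we take the minimum.

\begin{lemma}\label{lem:flux}
There is a finitely supported real $1$-cochain $a$ such that $f:=k+da$ satisfies
$|f_p|\le C\rho(p)^{-2}$.
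\end{lemma}

\begin{proof}
Let a function of sum zero on a box of cubes of side $n$ be bounded by $A$.
Averaging along one coordinate after another writes it as the coboundary of a
$2$-cochain in the box that is bounded by $CnA$. Let $\psi_i^c$ be the uniform
probability on the box of side $2^i$ with lowest cube $c$, and let $i_0$ be least
with $2^{i_0}\ge|c-c'|$. Apply this to $\psi_i^c-\psi_{i+1}^c$ and
$\psi_{i+1}^{c'}-\psi_i^{c'}$ for $i<i_0$, and to $\psi_{i_0}^c-\psi_{i_0}^{c'}$.
The cochains at scale $i$ are bounded by $C4^{-i}$ and vanish where $\rho>C2^i$.
Their sum $f$ has the stated bound, and $df=dk$. A finitely supported closed
$2$-cochain on $\ZZ^3$, such as $f-k$, is the coboundary of a finitely supported
$1$-cochain.
\end{proof}

Choose $\zeta$ in the Lie algebra of $\sT$ with $e^\zeta=z$. We shall twice use
the following local gauge. Let $a$ be any real $1$-cochain, and take a box of side
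at most $n$ that contains neither $c$ nor $c'$. In this box $k=d\mathsf n$ with
$\mathsf n$ integer valued. Also $k+da$ is closed there, so the axial gauge gives
$k+da=d\alpha$. Hence, in the box,
\begin{equation}\label{eq:local}
a=\alpha-\mathsf n+d\varphi,\qquad|\alpha|\le Cn\max|k+da|,
\end{equation}
for some real function $\varphi$. The change $\theta\to\theta e^{(a-\alpha)\zeta}$
is the transformation \eqref{eq:sym} with the cochain $-\mathsf n$ and with
$g_x=e^{-\varphi_x\zeta}$. It takes the twist $0$ to the twist $k$.

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
The case $c=c'$ is trivial. Let $a$ and $f$ be as in Lemma~\ref{lem:flux}.

\emph{Step 1 (clusters).} The \emph{clusters} $\fK$ are the $*$-connected
components of $\bigcup_{\square\in\cO}\square^+$. Let $\mathcal E$ be the event
that every cluster satisfies
\[
\diam\fK\le\frac b{10}\bigl(\rho(\fK)/b\bigr)^{1/4}.
\]
A cluster built from $n$ open cells has diameter at most $3nb$. If it violates
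this bound, then $\rho(\fK)<(30n)^4b$, which leaves at most $C^n$ choices for its
open cells, with $C$ absolute. We fix $\lambda_0$ by Lemma~\ref{lem:open}, with
$p=1/(3C)$. Then $\PP(\mathcal E)\ge\frac12$ for every $\Lambda$.

Since $\diam\fK\ge2b$, on $\mathcal E$ we have $\rho(\fK)\ge20^4b$ and
$\diam\fK\le\rho(\fK)/10$. Call a cluster \emph{active} if it comes within
distance $2$ of the support of $a$ or of $k$. On $\mathcal E$, these supports and
the active clusters lie in a bounded region that does not depend on $\Lambda$. We
choose $\Lambda$ so that its complement is at distance more than $3b$ from this
region.

\emph{Step 2 (the deformation).} Fix $\cO\in\mathcal E$. For each active cluster
$\fK$ apply \eqref{eq:local} in the smallest box that contains all sites within
distance $2$ of $\fK$. This gives $\alpha_\fK$ and $\varphi_\fK$, with
\[
|\alpha_\fK|\le C\diam\fK\cdot\rho(\fK)^{-2}\le C'\rho(\fK)^{-7/4}.
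\]
Let $a':=a-\alpha_\fK$ on the edges that start in an active cluster $\fK$, and
$a':=a$ on all other edges. Then $f':=k+da'$ satisfies
\begin{equation}\label{eq:fprime}
|f'_p|\le C'\rho(p)^{-7/4},\qquad\text{and hence}\qquad\sum_p|f'_p|^2\le C' .
\end{equation}
Define $\Psi_\pm$ by $\theta\to\theta e^{\pm a'\zeta}$ and by
$\eta_x\to\Ad(e^{\mp\varphi_\fK(x)\zeta})\eta_x$ for $x$ in an active cluster
$\fK$, the other $\eta_x$ being kept. These maps are bijections that preserve
$d\theta\,d\eta$ and each $|\eta_x|$.

We compare $\cW_\cO^{\pm k}\circ\Psi_\pm$ with $\cW_\cO^0$ factor by factor. On an
active cluster, $\Psi_\pm$ agrees with a transformation \eqref{eq:sym} that takes
the twist $0$ to $\pm k$. On the other clusters nothing changes. So the factors
$u_\square-v_\square$ of the open cells are the same in the two weights. So are
$u_\partial$, $e^{-|\eta|^2/2}$ and the indicators in the $v_\square$. Therefore
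\[
\cW_\cO^{\pm k}\circ\Psi_\pm=\cW_\cO^0\,e^{-\mathcal I_\pm},
\]
where $\mathcal I_\pm$ is the change of $\sum_xt_xh_x^0-\log\det\sP$. The
coefficients $t_x\in\{1,1+\delta\}$ are determined by $\cO$.

\emph{Step 3 (the cost).} We claim that $\mathcal I_++\mathcal I_-\le C'$. The
edge terms of $h_x^0$ do not change, because $\sT$ fixes the Higgs field. The
plaquette terms become $\frac\beta2|\theta_pe^{\pm f'_p\zeta}-1|^2$. Their first
variations cancel in $\mathcal I_++\mathcal I_-$, and the rest is at most
$C'\sum_p|f'_p|^2\le C'$.

For the determinant, write
\[
-\log\det\sP=\mathrm{const}+\sum_{x\in\Lambda}\sum_{i\ge1}\frac1i\,\ell_{x,i}(\theta),
\qquad\ell_{x,i}:=\tr(\sR^i)_{xx}.
\]
The function $\ell_{x,i}$ is invariant under \eqref{eq:sym}, is bounded by
$C\vartheta^i$, and depends on $\theta$ only within distance $is+1$ of $x$. We show
that
\begin{equation}\label{eq:second}
\bigl|\ell_{x,i}(\theta e^{a'\zeta})+\ell_{x,i}(\theta e^{-a'\zeta})-2\ell_{x,i}(\theta)\bigr|
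\le C'i^4\vartheta^i\rho(x)^{-7/2}.
\end{equation}
If $\rho(x)\le10is$, this follows from the bound on $\ell_{x,i}$. Otherwise apply
\eqref{eq:local} to $a'$ in the box of radius $is+2$ about $x$. By invariance, we
may replace $a'$ in \eqref{eq:second} by a cochain $\alpha'$ supported in this
box, and \eqref{eq:fprime} gives $|\alpha'|\le C'i\rho(x)^{-7/4}$. Along the curve
$\theta e^{t\alpha'\zeta}$, the first two derivatives of $\sR$ have norms at most
$C'\max|\alpha'|$ and $C'\max|\alpha'|^2$, and $\|\sR\|\le\vartheta$ throughout.
So the second derivative of $\sR^i$ has norm at most
$C'i^2\vartheta^i\max|\alpha'|^2$. This proves \eqref{eq:second}. Its right side
has a sum over $x$ and $i$ that is bounded uniformly in $c,c'$, and the claim
follows.

\emph{Step 4.} The conditional expectation of $D_{\pm k}$ is the ratio of the
total masses of $\cW^{\pm k}$ and $\cW^0$. In the numerator we discard the terms
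with $\cO\notin\mathcal E$ and change variables by $\Psi_\pm$ in the others. This
gives $\mu(D_{\pm k})\ge\int_{\mathcal E}e^{-\mathcal I_\pm}\,d\PP$. By Step~3,
$e^{-\mathcal I_+}+e^{-\mathcal I_-}\ge2e^{-C'/2}$. Hence
$\Theta_\mu(c,c')+\Theta_\mu(c',c)\ge2e^{-C'/2}\,\PP(\mathcal E)\ge e^{-C'/2}$.
\end{proof}

\section{Proof of the main theorems}\label{sec:6}

\subsection{The chain}

Under the hypotheses of Theorem~\ref{thm:mono}, condition \eqref{eq:crit} holds
for all $r$ with one value of $m\in(0,1]$. Theorem~\ref{thm:crit} then gives the
area law for each irreducible $\varrho$ with $\varrho(z)\ne1$. The constants are
chosen in the order $\lambda_0$; $\beta,\kappa,\nu$; $m$; $r$; $t$; $\ell$, and
$\sigma=1/(2\ell^2)$. The number $\lambda_0$ does not depend on $z$. It remains to
check the hypotheses in the two models.

\subsection{The two models}

\begin{proof}[Proof of Theorem~\ref{thm:GG}]
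Elements of finite order are dense in the centre of $G$, so one of them, $z$, has
$\varrho(z)\ne1$. It acts trivially in the adjoint representation. Let $\sT=\sA$
be a maximal torus; it contains $z$. Let $\hat\Phi$ be the intersection of $\Phi$
with a closed Weyl chamber, and let $\cV:=0$. Then (A1) to (A3) hold, and
$f_{\rm deg}=0$. If $\kappa\ge\kappa_0(1+\beta)^{199/200}$, then
$\lambda\ge\kappa_0$ and
\[
\lambda^{199/200}\le\beta^{199/200}+\kappa^{199/200}
\le(\kappa_0^{-1}+\kappa_0^{-1/200})\,\kappa .
\]
So Theorem~\ref{thm:mono} applies when $\kappa_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dYM}]
\emph{Step 1 (three-dimensional form).} Collect the $n$ links over an edge of
$\ZZ^3$ into an element of $G:=SU(N)^n\subseteq U(Nn)$. Collect the $n$ links of
the circle over $x$ into $\phi_x\in\Phi:=SU(N)^n\subseteq M_N(\CC)^n$. Put
$(\pi(g)\phi)_i:=g_i\phi_ig_{i+1}^{-1}$, with indices modulo $n$. Then
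\eqref{eq:dYM} is the model \eqref{eq:H} with $\kappa=\beta$, where $\nu$ has Haar
density proportional to $e^{-hP(\Omega)}$ and $\Omega=\phi_1\cdots\phi_n$. A Wilson
loop in one layer corresponds to a representation of one factor of $G$. The
element $z:=e^{2\pi i/N}(1,\dots,1)$ acts trivially on $\Phi$.

\emph{Step 2 ((A1) to (A3)).} If $P(\Omega)=0$, Newton's identities show that the
elementary symmetric functions $e_j$ of the eigenvalues vanish for
$1\le j\le N/2$. As $e_{N-j}=\bar e_j$, the characteristic polynomial is
$t^N+(-1)^N$. Conversely, a matrix $\Omega_*\in SU(N)$ with this polynomial has
$P(\Omega_*)=0$. By compactness there is $\varepsilon_0>0$ such that
$P(\Omega)\le2\varepsilon_0$ forces distinct eigenvalues. Put
$\cV:=P(\Omega)/\varepsilon_0$.

Let $\sT$ consist of the $(g,\dots,g)$ with $g$ diagonal. Let $\hat\Phi$ consist of
the $(1,\dots,1,\Omega)$ with $\Omega=\mathrm{diag}(e^{i\alpha_j})$, where
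$\alpha_1\ge\dots\ge\alpha_N\ge\alpha_1-2\pi$ and $\sum_j\alpha_j=0$. The orbits
in $\Phi$ correspond to the conjugacy classes of $\Omega$, and each class contains
exactly one such matrix. The stabilizer of $(1,\dots,1,\Omega)$ consists of the
$(g,\dots,g)$ with $g\Omega=\Omega g$. So (A1) to (A3) hold.

\emph{Step 3 (the bound on $\|f_{\rm deg}\|_*$).} Work on
$(\ZZ/L\ZZ)^3\times\ZZ/n\ZZ$, with the partition function $Z_h$ of \eqref{eq:dYM},
and put $\omega:=\beta^{-(N^2-1)/2}$. The probability that $\cV>1$ at all sites is
at most $e^{-h\varepsilon_0L^3}Z_0/Z_h$.

To bound $Z_0$, keep only the plaquettes that contain the first direction and lie
between $x_1=0$ and $x_1=L-1$. Integrate the transverse links in the slices
$x_1=L-1,\dots,1$, in this order. Each occurs in one remaining plaquette and
contributes at most $C\omega$. Thus $Z_0\le(C\omega)^{3nL^2(L-1)}$.

To bound $Z_h$, use gauge invariance to set the links of a spanning tree equal to
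$1$, with a tree that avoids the last link of each circle. There are $3nL^3+1$
other links. Restrict the last link of each circle to lie within $\beta^{-1/2}$ of
$\Omega_*$, and the rest to lie within $\beta^{-1/2}$ of $1$. Then each plaquette
has action at most $C$, and $P(\Omega_x)\le\varepsilon_0/2$ if $\beta$ is large.
Thus $Z_h\ge e^{-h\varepsilon_0L^3/2}(c\omega)^{3nL^3+1}$.

The powers of $\omega$ cancel to leading order in $L$, so
$\|f_{\rm deg}\|_*\le Ce^{-h\varepsilon_0/2}$ with $C$ independent of $\beta$ and
$h$. This is at most $\frac12$ for $h\ge h_0$. Finally, $\lambda=2\beta$ and
$\kappa=\beta$ satisfy the other hypotheses of Theorem~\ref{thm:mono} for
$\beta\ge\beta_0$. Since $\lambda_0$ does not depend on $\nu$, the threshold
$\beta_0$ does not depend on $h$.
\end{proof}

\section{Corollaries}\label{sec:7}

\begin{proof}[Proof of Corollary~\ref{cor:slab}]
Let $\sT_0\subset SU(N)$ be the diagonal subgroup. Take $G=\sT_0\times SU(N)^n$,
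$\Phi=SU(N)^n$ with Haar measure, $(\pi(g)\phi)_i=g_{i-1}\phi_ig_i^{-1}$ and
$\kappa=\beta$. Then $\Phi$ is a single orbit, and the stabilizer of
$(1,\dots,1)$ is $\sT=\{(g,\dots,g):g\in\sT_0\}$. So (A1) to (A3) hold with
$\hat\Phi=\{(1,\dots,1)\}$ and $\cV=0$. Apply Theorems~\ref{thm:mono}
and~\ref{thm:crit} with $z=e^{2\pi i/N}(1,\dots,1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pure}]
Take $\Phi=\{0\}$ and $z=e^{2\pi i/N}$. Condition \eqref{eq:crit} holds with
$m^2=cr^{-\alpha}$. Since $\alpha N/2<1$, we have $r\ge A_0m^{-N}$ for large $r$.
\end{proof}

\begin{remark}[The abelian case]
For pure U(1) theory, Lemma~\ref{lem:flux} is all that is needed from
Section~\ref{sec:5}. Take $z=-1$ and shift the link angles by $\pm\pi a$. The two
changes of the action add up to at most $\pi^2\beta\sum_pf_p^2$, so
$\Theta_\mu\ge e^{-C\beta}$, and Theorem~\ref{thm:crit} applies at every $\beta$.
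By Ginibre's inequality \cite{Gi70}, the loop in a box with free boundary
conditions is at most the loop on any larger torus. This recovers the area law of
\cite{To26} without a cluster expansion, though not its explicit bound on the
string tension.
\end{remark}

\end{document}
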